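\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=0.85in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{\bf The Probabilistic Interpretation of Modulus for Crossing Curves and the Minimal Area Problem}
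\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Ga$ be a union of homotopy classes of loops on a closed Riemann surface. If the extremal curves for the modulus of $\Ga$ do not cross, they are trajectories of a quadratic differential. We treat arbitrary $\Ga$, whose extremal curves may have to cross. We show that the modulus is attained by a metric of class $W^{1,2}$ that is admissible for every loop in $\Ga$, and that the directions of the extremal curves average to a holomorphic quadratic differential. The modulus, the extremal metric and a measure on the extremal curves are limits of their discrete counterparts. We then solve the minimal area problem posed by Zwiebach in 1990. Every Riemann surface of finite type and negative Euler characteristic has a unique metric of least reduced area in which all noncontractible loops have length at least one, and this metric is a flat cylinder near each puncture. The string vertices defined by these metrics are compact, and sewing them covers moduli space exactly once. These conclusions were previously known in genus zero, and in higher genus only under unproved existence and regularity assumptions.
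\end{abstract}

\tableofcontents

\section{Introduction and results}\label{intro}

The modulus of a curve family is well understood when its extremal curves do not cross. The extremal metric then comes from a harmonic function or a quadratic differential \cite{jenkins,strebel}, and the extremal curves are trajectories carrying a transverse measure. For the connecting family of a quadrilateral, Albin, Lind and Poggi-Corradini \cite{ALP} recovered this measure as a limit of optimal probability mass functions (pmfs) for discrete modulus. They select the pmf whose paths do not cross, and they rely on the convergence of discrete harmonic functions \cite{GJN}. That convergence has since been extended considerably \cite{BCLR,BP,BG,pechersky}. When the extremal curves cross, there is no harmonic function to work with. In this paper we show that the measure on curves can take its place.

Let $X$ be a Riemann surface. By a {\it family} we mean a nonempty union $\Ga$ of nontrivial free homotopy classes of loops. A conformal metric $\rho$ is {\it admissible} if every $\ga\in\Ga$ has length $\ell_\rho(\ga)\ge1$, and $\Mod\Ga$ is the infimum of the areas $\int\rho^2\,dA$ of admissible metrics. An {\it extremal pair} $(\rho,\mu)$ consists of an admissible metric $\rho$ of locally finite area and a measure $\mu$ on $\Ga$ such that
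\begin{equation}\label{eq:pair}
\ell_\rho(\ga)=1\ \text{ for $\mu$-a.e.\ }\ga,
\qquad
\int \ell_f(\ga)\,d\mu(\ga)=\int_X f\rho\,dA\ \text{ for every metric }f.
\end{equation}
The second condition says that $\rho$ is the expected usage of the surface by the loops. It is the continuous version of the optimality condition for pmfs in \cite{ACFP,AP}.

In a local coordinate $z$, write $\langle\cdot\rangle$ for the average over the directions $\theta$, $|\theta|=1$, in which the loops pass through a point (see Section \ref{sec:loops}). Set
\begin{equation}\label{eq:hopf}
q=\rho^2\,\langle\bar\theta^{\,2}\rangle\,dz^2 .
\end{equation}
Our first result replaces the Jenkins--Strebel theorem when crossings are allowed.

\begin{thm}\label{thm:reg}
Every family on a closed Riemann surface has an extremal pair $(\rho,\mu)$. The metric $\rho$ has area $\Mod\Ga$, and up to null sets it is the only admissible metric with this area.

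Moreover, every extremal pair on any Riemann surface has the following properties.
\begin{itemize}
\item[{\rm (i)}] $\rho\in W^{1,2}_\loc$. In a coordinate disk $D_r$ with compact closure, and with an absolute constant $C$,
\[
\int_{D_{r/2}}|\nabla\rho|^2\,dA\le \frac{C}{r^2}\int_{D_r}\rho^2\,dA .
\]
\item[{\rm (ii)}] $q$ is a holomorphic quadratic differential, and $|q|\le\rho^2$. Equality holds almost everywhere if and only if the loops pass through almost every point of $\{\rho>0\}$ in a single unoriented direction.
\end{itemize}
\end{thm}

Minimizers in a generalized sense have long been known. Fuglede's theory \cite{fuglede} gives one in $L^2$ that is admissible for almost every loop. Dual measures on curves appear in the work of Gromov \cite{gromov} and Bavard \cite{bavard} on systoles, in congested transport \cite{CJS}, and in great generality in \cite{ADS}. Calabi \cite{calabi} studied variational equations for extremal systolic metrics that are piecewise smooth. The new points in Theorem \ref{thm:reg} are (i), (ii), and admissibility for every loop, with no regularity assumed. The proof of (i) combines inner variations with the idea of regularity via duality, for which see \cite{santambrogio}.

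We obtain the extremal pair as a limit of discrete ones. Densities on the edges of a grid give the wrong limit for crossing curves (Example \ref{ex:edges}), so we put them on cells. Given a partition $E$ of $X$ into cells, let $\Mod_E\Ga$ be the discrete modulus in which a loop uses each cell according to the length it spends there. Let $\rho_E$ be the extremal density. See Section \ref{sec:discrete} for the definitions.

\begin{thm}\label{thm:conv}
Let $X$ be a closed Riemann surface with a smooth conformal background metric. There are $C,h_0>0$ such that, for every family $\Ga$ and every partition $E$ of mesh $h\le h_0$,
\[
\Mod\Ga\le\Mod_E\Ga\le(1+Ch)\Mod\Ga,\qquad \|\rho_E-\rho\|_2^2\le Ch\Mod\Ga .
\]
If the meshes of $E_n$ tend to zero and $\mu_n$ are asymptotically optimal pmfs, then the measures $(\Mod_{E_n}\Ga)\,\mu_n$ are tight. Each of their subsequential limits forms an extremal pair with $\rho$.
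\end{thm}

The constants depend neither on $\Ga$ nor on the shapes of the cells.

Our main application concerns the family $\Ga(X)$ of all noncontractible loops. Let $X$ have genus $g$ and $n\ge0$ punctures, with $2g-2+n>0$. Admissible metrics have infinite area near a puncture, so one minimizes the {\it reduced area}, defined in (\ref{eq:reduced}). Zwiebach \cite{Z90,Z91,Z93} posed this problem in order to define the interactions of closed string field theory. (He normalizes lengths by $2\pi$ instead of $1$.) In genus zero he solved it with quadratic differentials. In higher genus the extremal curves can cross. Wolf and Zwiebach \cite{WZ} derived the expected structure assuming that a sufficiently regular minimizer exists. Headrick and Zwiebach \cite{HZ1,HZ2} recast the problem as a convex program and computed examples numerically, and (\ref{eq:pair}) is a form of their sum rule. To our knowledge the problem has remained open; see the discussion in \cite{CZ}.

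\begin{thm}\label{thm:minarea}
Let $X$ be a Riemann surface of genus $g$ with $n$ punctures, where $2g-2+n>0$.
\begin{itemize}
\item[{\rm (i)}] Up to null sets, there is exactly one metric $\rho$ of least reduced area that is admissible for $\Ga(X)$. It belongs to an extremal pair, and so it is in $W^{1,2}_\loc$.
\item[{\rm (ii)}] Each puncture has a neighborhood that is conformally isometric to a flat semi-infinite cylinder of circumference $1$.
\item[{\rm (iii)}] If $n\ge1$, then $\rho$ is locally bounded below away from finitely many points, and its path distance is a metric inducing the topology of $X$.
\end{itemize}
\end{thm}

The maximal flat cylinder at a puncture gives a canonical local coordinate, up to rotation. Two punctures can be {\it sewn} by joining their cylinders, with any twist, into a neck of height $1+t$, where $t\ge0$ (see Section \ref{sec:sewing}). Let $\cM_{g,n}$ be the moduli space. Following \cite{Z93}, define the {\it string vertex} $\cV_{g,n}\subset\cM_{g,n}$ as the set of surfaces in which every flat cylinder of circumference $1$ and height greater than $1$ surrounds a puncture. We also call such a surface a vertex.

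\begin{thm}\label{thm:vertices}
Let $2g-2+n>0$.
\begin{itemize}
\item[{\rm (i)}] The set $\cV_{g,n}$ is compact, and the canonical local coordinates depend continuously on the surface.
\item[{\rm (ii)}] Every surface in $\cM_{g,n}$ is obtained by sewing vertices along a possibly empty set of pairs of punctures, with all parameters $t$ positive. The sewing data are unique up to isomorphism, and the sewn metric is the minimal area metric.
\item[{\rm (iii)}] The boundary of $\cV_{g,n}$ in $\cM_{g,n}$ consists exactly of the surfaces obtained by a single sewing with $t=0$, either of two vertices to each other or of one vertex to itself.
\end{itemize}
\end{thm}

Part (ii) says that the Feynman diagrams of the theory cover moduli space exactly once. Part (iii) is the geometric master equation of \cite{Z93}, as an identity of sets. Costello and Zwiebach \cite{CZ} have constructed different vertices using hyperbolic geometry. The cutting and sewing scheme in our proof is that of \cite{WZ,Z93}. Our contribution is to make it unconditional, and to prove compactness and continuity. We do not prove that $\rho$ is continuous or that $\partial\cV_{g,n}$ is piecewise smooth.

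The paper is arranged as follows. Section \ref{background} collects definitions, preliminary lemmas and two examples. Theorems \ref{thm:reg} and \ref{thm:conv} are proved in Section \ref{sec:reg}. In Section \ref{sec:minarea} we use the inequality $\rho^2\ge|q|$ to show that every long annulus contains a flat cylinder, and we deduce Theorem \ref{thm:minarea}. Section \ref{sec:vertices} proves Theorem \ref{thm:vertices}.

\section{Background and examples}\label{background}

\subsection{Loops, metrics and measures}\label{sec:loops}

Fix a smooth complete conformal background metric on $X$, with length element $ds$ and area element $dA$. A {\it metric} is a Borel function $\rho:X\to[0,\infty]$, standing for $\rho\,ds$. In a holomorphic coordinate we use $|dz|$ as the background and rescale $\rho$ accordingly. Lengths, areas and (\ref{eq:pair}) do not depend on this choice.

A {\it loop} is a Lipschitz map $\ga:\R/\Z\to X$, and $\ell_\rho(\ga)=\int_\ga\rho\,ds$. We view loops inside the space of continuous maps with the uniform topology, where any union of homotopy classes is open and closed. When taking limits of measures, we first reparametrize the loops by constant speed.

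A Borel measure $\mu$ on loops has {\it barycenter} $\beta$ if $\int\ell_f\,d\mu=\int f\beta\,dA$ for every metric $f$. In that case $\mu$-almost every loop spends zero length in any given set of zero area. In a coordinate disk, push arc length forward to the position $z$ and the unit tangent $\theta$ of the loop, and integrate against $\mu$. Disintegrating the result gives a probability measure on directions at almost every point of $\{\beta>0\}$. Its mean is denoted by $\langle\cdot\rangle$, so that
\begin{equation}\label{eq:directions}
\int\!\!\int_\ga F(z,\theta)\,ds\,d\mu(\ga)=\int\langle F(z,\cdot)\rangle\,\beta(z)\,dA
\end{equation}
for Borel $F\ge0$. Under a change of coordinate $w=w(z)$, the direction $\theta$ is multiplied by $w'/|w'|$ and $\rho$ is divided by $|w'|$. Hence (\ref{eq:hopf}) defines a measurable quadratic differential, which we take to be zero where $\rho=0$.

The next lemma is a local form of Beurling's criterion \cite{ahlfors}.

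\begin{lemma}\label{lem:beurling}
Let $(\rho,\mu)$ be an extremal pair. Let $\rho'$ be admissible and equal to $\rho$ outside a compact set $K$. Then
\[
\int_K\rho^2\,dA+\int_K(\rho'-\rho)^2\,dA\le\int_K(\rho')^2\,dA .
\]
\end{lemma}

\begin{proof}
For $\mu$-a.e.\ $\ga$ we have $\ell_{\rho'}(\ga)\ge1=\ell_\rho(\ga)$, and so $\ell_{\rho'1_K}(\ga)\ge\ell_{\rho1_K}(\ga)$. Integrating gives $\int_K\rho\rho'\ge\int_K\rho^2$, which is equivalent to the claim.
\end{proof}

\begin{lemma}\label{lem:tight}
Let $\mu_k$ be measures of bounded total mass, carried by the constant speed loops of a family $\Ga$ that lie in a fixed compact set. Suppose that $b\in L^2$ and $\int\ell_f\,d\mu_k\to\int fb\,dA$ for all continuous $f\ge0$. Then the $\mu_k$ are tight. Every subsequential limit is carried by $\Ga$ and has a barycenter $\beta\le b$.
\end{lemma}

\begin{proof}
Taking $f=1$ bounds the integrals of the Lipschitz constants of the loops. Tightness follows from Markov's inequality and the Arzel\`a--Ascoli theorem. The Lipschitz constant is lower semicontinuous and homotopy classes are open and closed, so a limit $\mu$ is carried by $\Ga$. For continuous $f>0$ the length $\ell_f$ is lower semicontinuous, and therefore $\int\ell_f\,d\mu\le\int fb\,dA$. This says that the measure $B\mapsto\int\ell_{1_B}\,d\mu$ is at most $b\,dA$.
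\end{proof}

\subsection{Discrete modulus and its probabilistic interpretation}\label{sec:discrete}

Let $X$ be closed. A {\it partition} $E$ is a decomposition of $X$ into finitely many Borel cells of positive area, and its {\it mesh} is the largest diameter of a cell. Let $\si(e)$ be the area of the cell $e$, and let $\cN(\ga,e)$ be the background length of $\ga$ in $e$. In the notation of \cite{ACFP,ALP},
\[
\Mod_E\Ga=\min\Big\{\sum_{e\in E}\si(e)\rho(e)^2:\ \rho\ge0,\ \sum_{e\in E}\cN(\ga,e)\rho(e)\ge1\text{ for all }\ga\in\Ga\Big\}.
\]
We identify densities with metrics that are constant on cells. The two notions of admissibility then agree, so $\Mod_E\Ga\ge\Mod\Ga$. Noncontractible loops have background length bounded below, so $\Mod_E\Ga$ is bounded above independently of $E$.

For a finitely supported pmf $\mu$ on $\Ga$, set $b_\mu(e)=\si(e)^{-1}\bE_\mu[\cN(\ga,e)]$. Then $\|b_\mu\|_2^2$ is the expected weighted overlap of two independent loops with law $\mu$. The probabilistic interpretation of \cite{ACFP,AP} takes the form
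\begin{equation}\label{eq:prob}
(\Mod_E\Ga)^{-1}=\inf_\mu\|b_\mu\|_2^2 .
\end{equation}
Since $\Ga$ is infinite, we recall the reason. Let $b$ be the point of least norm in the closure of the convex set $\{b_\mu\}$. It is nonzero because lengths are bounded below. We have $\int b\,b_\mu\ge\|b\|_2^2$ for every $\mu$, and in particular for point masses. Thus $b/\|b\|_2^2$ is admissible. Conversely, an admissible density $\rho$ satisfies $\int\rho b\ge1$, so $\|\rho\|_2\ge\|b\|_2^{-1}$. This proves (\ref{eq:prob}) and shows that $\rho_E=b/\|b\|_2^2$.

We call finitely supported pmfs $\mu_n$ {\it asymptotically optimal} for the partitions $E_n$ if
\[
(\Mod_{E_n}\Ga)\,\|b_{\mu_n}\|_2^2\to1 .
\]

\subsection{Sobolev metrics}\label{sec:sobolev}

We use standard facts about $\rho\in W^{1,2}_\loc$ in the plane \cite[Chapter 4]{EG}. The function $\rho$ is in $L^4_\loc$. Every point outside a set $\Sigma_\rho$ of Hausdorff dimension zero is a Lebesgue point, and the Lebesgue values give the trace of $\rho$ on each smooth arc. The {\it precise representative} of $\rho$ equals the Lebesgue value off $\Sigma_\rho$ and equals $\infty$ on $\Sigma_\rho$.

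We also need a smoothing operator that respects homotopy classes. Given a compact set $K$, choose compactly supported smooth vector fields $\xi_1,\dots,\xi_N$ that span the tangent plane near $K$. For $t\in\R^N$, let $\Phi_t$ be the time-one flow of $\sum t_j\xi_j$. Let $S_\ep f(x)$ be the average of $f(\Phi_{\ep t}(x))$ against a fixed smooth probability density supported in $\{|t|<1\}$.

For $x$ near $K$, the map $t\mapsto\Phi_t(x)$ is a submersion at $0$. So for small $\ep$, the operator $S_\ep$ has near $K$ a smooth kernel that is at most $C\ep^{-2}$ and is supported within distance $C\ep$ of the diagonal. Since $\Phi_{\ep t}$ is within $C\ep$ of the identity in $C^1$, we have, near $K$,
\begin{equation}\label{eq:smooth}
\ell_{S_\ep f}(\ga)\ge(1-C\ep)\inf_{|t|\le\ep}\ell_f(\Phi_t\circ\ga),
\qquad
|\nabla S_\ep f(x)|\le \frac{C}{\ep^{2}}\int_{B(x,C\ep)}|\nabla f|\,dA .
\end{equation}
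Also $S_\ep f\to f$ in $W^{1,2}$ near $K$ when $f\in W^{1,2}_\loc$.

\begin{lemma}\label{lem:precise}
Let $\rho\ge0$ be the precise representative of a function in $W^{1,2}_\loc$.
\begin{itemize}
\item[{\rm (a)}] On a plane domain, let $d(z,z')$ be the infimum of the $\rho$-lengths of polygonal paths from $z$ to $z'$. Then $d$ is continuous, and every rectifiable arc from $z$ to $z'$ has $\rho$-length at least $d(z,z')$.
\item[{\rm (b)}] On a Riemann surface, suppose that metrics $\rho_k$ converge to $\rho$ in $L^2_\loc$, and that for every compact $K$,
\[
\liminf_{k\to\infty}\ \inf\{\ell_{\rho_k}(\ga):\ga\in\Ga,\ \ga\subset K\}\ge1 .
\]
Then $\rho$ is admissible for $\Ga$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r=|z-z'|$ be small, let $B$ be the disk of radius $2r$ about $z$, and let $\rho_B$ be the mean of $\rho$ on $B$. The scaled trace and Poincar\'e inequalities give
\[
d(z,z')\le\ell_\rho([z,z'])\le r\big(\rho_B+C\|\nabla\rho\|_{L^2(B)}\big).
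\]
Since $\rho\in L^4_\loc$, the function $d$ is locally H\"older with exponent $1/2$. Moreover,
\[
\limsup_{z'\to z}\frac{d(z,z')}{|z-z'|}\le\rho(z)\qquad\text{for }z\notin\Sigma_\rho .
\]
Parametrize an arc $\ga$ by arc length on $[0,L]$, and put $F(t)=d(\ga(0),\ga(t))$. The set $F(\ga^{-1}(\Sigma_\rho))$ is null, because it lies in a H\"older image of a set of dimension zero. At every other $t$, the pointwise Lipschitz constant of $F$ is at most $\rho(\ga(t))<\infty$. So the image of these parameters has measure at most $\ell_\rho(\ga)$. The image of $F$ contains $[0,F(L)]$, which proves (a).

For (b), first let $\ga\in\Ga$ be piecewise smooth. For fixed $\ep$, the functions $S_\ep\rho_k$ converge to $S_\ep\rho$ uniformly on $\ga$. Hence (\ref{eq:smooth}) gives $\ell_{S_\ep\rho}(\ga)\ge1-C\ep$. Letting $\ep\to0$ and using continuity of the trace, we get $\ell_\rho(\ga)\ge1$. Now split a general $\ga\in\Ga$ into arcs that lie in coordinate disks. By (a), we can replace the arcs with polygonal paths in the same disks, increasing the length by an arbitrarily small amount. The new loop is homotopic to $\ga$, so $\ell_\rho(\ga)\ge1$.
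\end{proof}

\subsection{Examples}

\begin{example}\label{ex:torus}
Let $X=\C/(\Z+i\Z)$ and $\Ga=\Ga(X)$. The metric $\rho\equiv1$ is admissible. Given $\lambda\in[0,1]$, spread mass $\lambda$ uniformly over the horizontal circles and mass $1-\lambda$ uniformly over the vertical ones. This gives an extremal pair, with $q=(2\lambda-1)\,dz^2$. So $\Mod\Ga=1$. In general neither $\mu$ nor $q$ is unique, and $|q|$ can be strictly less than $\rho^2$.
\end{example}

\begin{example}\label{ex:edges}
On the same torus, take the $n\times n$ grid with unit edge weights, and consider the edge modulus of its noncontractible cycles. The $2n$ horizontal and vertical cycles are edge-disjoint, and each forces energy at least $1/n$. The constant density $1/n$ is admissible and has energy $2$. Thus the edge modulus is $2$ for every $n$, while the continuous modulus is $1$. Two loops that cross at a vertex do not overlap on an edge. For this reason the edge discretization of \cite{ALP} does not extend to crossing families.
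\end{example}

\section{Convergence and regularity of extremal pairs}\label{sec:reg}

\subsection{Inner variations}

The main step is to move all the loops by a diffeomorphism and compare barycenters. We state it under a hypothesis that every extremal pair satisfies, and that we can check for the limit of the discrete problems.

\begin{prop}\label{prop:inner}
Let $\mu$ be a measure on loops with barycenter $\rho\in L^2_\loc$, such that $\ell_\rho=1$ almost everywhere. Suppose that, for each diffeomorphism $\Phi$ supported in a coordinate disk, $\ell_\rho(\Phi\circ\ga)\ge1$ for $\mu$-a.e.\ $\ga$. Then conclusions {\rm (i)} and {\rm (ii)} of Theorem \ref{thm:reg} hold.
\end{prop}

\begin{proof}
Let $D=D_r$ be a coordinate disk, let $\xi\in C_c^\infty(D;\C)$, and put $\Phi(z)=z+t\xi(z)$ for small real $t$. Let $J$ be the Jacobian of $\Phi$, and let $\beta_t$ be the barycenter of the image of $\mu$ under $\ga\mapsto\Phi\circ\ga$. By (\ref{eq:directions}) and a change of variables,
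\begin{equation}\label{eq:push}
\beta_t(\Phi(z))\,J(z)=\rho(z)\,\big\langle|D\Phi(z)\theta|\big\rangle .
\end{equation}
Since $\Phi$ is the identity outside $D$, almost every loop has at least as much $\rho$-length in $D$ after it is moved as before. Integrating gives $\int_D\rho\beta_t\ge\int_D\rho^2$, and therefore
\begin{equation}\label{eq:gap}
\int_D(\beta_t-\rho)^2\,dA\le\int_D\beta_t^2\,dA-\int_D\rho^2\,dA .
\end{equation}
We expand the right side. With absolute constants in the error terms,
\begin{align*}
|D\Phi\,\theta|&=\big|1+t(\xi_z+\xi_{\bar z}\bar\theta^{\,2})\big|=1+t\Re(\xi_z+\xi_{\bar z}\bar\theta^{\,2})+O(t^2|\nabla\xi|^2),\\
J&=1+2t\Re\xi_z+O(t^2|\nabla\xi|^2).
\end{align*}
Write $q$ also for the coefficient of $dz^2$ in (\ref{eq:hopf}). By (\ref{eq:push}),
\[
\int_D\beta_t^2\,dA=\int_D\rho^2\,\frac{\langle|D\Phi\,\theta|\rangle^2}{J}\,dA
=\int_D\rho^2\,dA+2t\Re\int_Dq\,\xi_{\bar z}\,dA+O\Big(t^2\int_D\rho^2|\nabla\xi|^2\,dA\Big).
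\]
The left side of (\ref{eq:gap}) is nonnegative for both signs of $t$. So the linear term vanishes for every $\xi$, and $q$ is holomorphic by Weyl's lemma. The rest of (ii) holds because $|\langle\bar\theta^{\,2}\rangle|\le1$, with equality exactly when $\theta^2$ is almost surely constant.

Now let $\xi=v\eta$, where $v\in\C$ is a unit vector and $\eta$ is a cutoff function with $\eta=1$ on $D_{3r/4}$ and $|\nabla\eta|\le8/r$. For small $t$, Equation (\ref{eq:push}) gives $\beta_t(z)=\rho(z-tv)$ on $D_{r/2}$. Thus (\ref{eq:gap}) implies
\[
\int_{D_{r/2}}\big(\rho(z-tv)-\rho(z)\big)^2\,dA\le\frac{Ct^2}{r^2}\int_{D_r}\rho^2\,dA .
\]
This bound on difference quotients proves (i).
\end{proof}

If $(\rho,\mu)$ is an extremal pair, then Lemma \ref{lem:precise}(b) with $\rho_k=\rho$ shows that the precise representative of $\rho$ is admissible too. It also satisfies (\ref{eq:pair}). From now on, the metric of an extremal pair is always its precise representative. In particular, $\rho^2\ge|q|$ at {\it every} point.

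\subsection{Proof of Theorems \ref{thm:reg} and \ref{thm:conv}}

Let $X$ be closed, let $E_n$ be partitions with mesh tending to zero, and let $\mu_n$ be asymptotically optimal. Write $M_n=\Mod_{E_n}\Ga$, $\rho_n=\rho_{E_n}$ and $b_n=M_nb_{\mu_n}$. Then $\|b_n\|_2^2=M_n+o(1)$. Admissibility of $\rho_n$ gives $\int\rho_nb_n\ge M_n$, and so $\|b_n-\rho_n\|_2\to0$.

\begin{claim}\label{cl:limit}
We have $M_n\to\Mod\Ga$, and $\rho_n$ converges in $L^2$ to some $\rho$. The measures $M_n\mu_n$ are tight, and each subsequential limit forms an extremal pair with the precise representative of $\rho$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:limit}]
Pass to a subsequence along which $M_n\to M$ and $b_n\to b$ weakly in $L^2$, so that $\|b\|_2^2\le M$. A continuous function $f$ is almost constant on cells, and therefore $M_n\int\ell_f\,d\mu_n\to\int fb\,dA$. By Lemma \ref{lem:tight}, a further subsequence of $M_n\mu_n$ converges to a measure $\mu$ on $\Ga$ with mass $M$ and barycenter $\beta\le b$. For every admissible $\rho'$,
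\[
M\le\int\ell_{\rho'}\,d\mu=\int\rho'\beta\,dA\le\|\rho'\|_2\,M^{1/2}.
\]
Hence $M\le\Mod\Ga$. Since $M_n\ge\Mod\Ga$, the whole sequence $M_n$ converges to $\Mod\Ga$. The admissible metrics form a convex set, so by the parallelogram law $\rho_n$ converges in $L^2$ to a limit $\rho$. It follows that $b=\rho$ and $\|\rho\|_2^2=M$.

Let $\mu'$ be any measure on $\Ga$ with a barycenter $\beta'\in L^2$. Then
\[
\int|\ell_{\rho_n}-\ell_\rho|\,d\mu'\le\|\rho_n-\rho\|_2\|\beta'\|_2\to0,
\]
so $\ell_\rho\ge1$ $\mu'$-almost everywhere. Taking $\mu'=\mu$ gives
\[
M\le\int\ell_\rho\,d\mu=\int\rho\beta\,dA\le\int\rho^2\,dA=M .
\]
Thus $\ell_\rho=1$ $\mu$-almost everywhere, and $\beta=\rho$ because $0\le\beta\le\rho$. Taking for $\mu'$ the image of $\mu$ under a diffeomorphism supported in a disk verifies the hypothesis of Proposition \ref{prop:inner}. So $\rho\in W^{1,2}$, and its precise representative is admissible by Lemma \ref{lem:precise}(b).
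\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Claim \ref{cl:limit} provides an extremal pair. Lemma \ref{lem:beurling} with $K=X$ gives minimality and uniqueness. Properties (i) and (ii) follow from Proposition \ref{prop:inner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
By Claim \ref{cl:limit}, only the rates remain to be proved. Let $E$ have mesh $h$, and set $f=S_h\rho$. By (\ref{eq:smooth}), the metric $(1-Ch)^{-1}f$ is admissible. Also $\|f\|_2\le(1+Ch)\|\rho\|_2$, by Minkowski's inequality.

Let $\bar f$ be the density whose value on each cell is the supremum of $f$ on that cell. The gradient bound in (\ref{eq:smooth}) gives
\[
f(x)\le\bar f(x)\le f(x)+\frac Ch\int_{B(x,Ch)}|\nabla\rho|\,dA,
\]
and so $\|\bar f\|_2\le\|f\|_2+Ch\|\nabla\rho\|_2$. Covering $X$ by finitely many disks, Theorem \ref{thm:reg}(i) gives $\|\nabla\rho\|_2\le C\|\rho\|_2$ with $C$ independent of $\Ga$. Since $(1-Ch)^{-1}\bar f$ is an admissible density, $\Mod_E\Ga\le(1+Ch)\Mod\Ga$. Finally, Lemma \ref{lem:beurling} gives $\|\rho_E-\rho\|_2^2\le\Mod_E\Ga-\Mod\Ga$.
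\end{proof}

\section{Minimal area metrics}\label{sec:minarea}

For the rest of the paper, all surfaces have finite type and negative Euler characteristic, and extremal pairs refer to the family of all noncontractible loops. We write
\[
Z(a,b)=\{w=x+iy\in\C/\Z:\ a<y<b\},
\]
and $Z[a,b]$ for the closed cylinder. An annulus in $X$ is {\it essential} if its core is noncontractible.

Fix a conformal coordinate $\zeta\in Z[0,\infty)$ around each puncture, with disjoint domains, and use $|d\zeta|$ as the background metric there. Let $X_T$ be the compact surface obtained by removing $\{\Im\zeta>T\}$ from each end. If $n=0$, then $X_T=X$. The {\it reduced area} of an admissible metric is
\begin{equation}\label{eq:reduced}
\mathcal A(\rho)=\lim_{T\to\infty}\Big(\int_{X_T}\rho^2\,dA-nT\Big).
\end{equation}
Each circle in an end has $\int(\rho-1)\,dx\ge0$, and $\rho^2-1=(\rho-1)^2+2(\rho-1)$. So the limit exists in $(-\infty,\infty]$. If it is finite, then $\rho-1$ is square integrable on the ends.

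\subsection{Flat cylinders}

\begin{defn}
A {\it flat cylinder} of an extremal pair is an essential conformal embedding of some $Z(a,b)$ under which $\rho$ pulls back to $|dw|$. We identify it with its image. It is {\it long} if its height $b-a$ is greater than $1$.
\end{defn}

\begin{lemma}\label{lem:circles}
Almost every loop that meets a long flat cylinder $F$ is a horizontal circle of $F$, traversed once. The heights of these circles are distributed according to Lebesgue measure, and $q=dw^2$ on $F$.
\end{lemma}

\begin{proof}
A noncontractible loop of length $1$ cannot be shortened by a homotopy. So inside $F$ it follows straight lines. A line that is not horizontal would cross all of $F$ and have length greater than $1$. A horizontal line never leaves $F$, and it closes up after length $1$. The last two statements follow from (\ref{eq:pair}) and (\ref{eq:hopf}).
\end{proof}

Conversely, the metric is flat wherever only one homotopy class is present.

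\begin{lemma}\label{lem:calibration}
Let $U\subset A$ be essential open annuli. Suppose that almost every loop that meets $U$ is contained in $A$. Then $\rho=|dw|$ on $U$, where $w:U\to\C/\Z$ is holomorphic and has degree one on a core curve.
\end{lemma}

\begin{proof}
Identify $A$ conformally with a straight cylinder and lift $\rho$ to the covering strip. Let $d$ be the distance from Lemma \ref{lem:precise}(a) on the strip. A closed polygon in $A$ with winding number $k$ splits into simple closed polygons and doubled segments, and at least $|k|$ of these polygons are essential. Hence $d(z,z+k)\ge|k|$. Fix $z_0$ and define
\[
u(z)=\inf_{k\in\Z}\big(k+d(z_0+k,z)\big).
\]
The infimum is at least $-d(z_0,z)$, so it is finite. We have $u(z+1)=u(z)+1$ and $|u(z)-u(z')|\le d(z,z')$. In particular, $u$ is continuous, $u\in W^{1,2}_\loc$, and $|\nabla u|\le\rho$.

Orient each loop contained in $A$ so that its winding number $k$ is positive. For almost every such loop,
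\[
1\le k=\int_\ga\nabla u\cdot\theta\,ds\le\ell_\rho(\ga)=1 .
\]
To justify the first equality, mollify $u$. The gradients converge in $L^2_\loc$, and hence a subsequence converges in $L^1$ along almost every loop. Equality throughout shows that $\rho\theta=\nabla u$ almost everywhere along almost every such loop.

Let $\psi$ be smooth on $A$, with $\nabla\psi$ compactly supported in $U$. Integrate the identity $\int_\ga\nabla\psi\cdot\theta\,ds=0$ over the loops contained in $A$. These include almost all the loops that meet $U$, so
\[
\int_U\nabla\psi\cdot\nabla u\,dA=0 .
\]
Functions $\psi$ with compact support in $U$ show that $u$ is harmonic there. A function $\psi$ equal to $0$ on one side of $U$ and to $1$ on the other shows that the conjugate function $v$ has no period. Finally, $|\nabla u|=\rho$ on $U$, so we can take $w=u+iv$.
\end{proof}

\subsection{Long annuli}

For a cylinder $Z$ that is conformally and essentially embedded in $X$, we compute $\rho$ and $\theta$ in the coordinate of $Z$ and define the {\it defect}
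\[
\cD(Z)=\int_Z\Big[(\rho-1)^2+\rho\,\big\langle1-|\Re\theta|\big\rangle\Big]\,dx\,dy .
\]
The next lemma turns a small defect into exact flatness. A bound in $L^2$ does not exclude thin channels where $\rho$ is small, through which other loops could enter. The holomorphic differential $q$ excludes them.

\begin{lemma}\label{lem:closing}
Let $H>1$. Suppose that $Z=Z(0,H)$ is conformally and essentially embedded in surfaces $X_k$ with extremal pairs $(\rho_k,\mu_k)$, and that its defect in $X_k$ tends to zero. Then, for each $\de>0$ and all large $k$, there are flat cylinders $Z(\de,H-\de)\to Z\subset X_k$ that converge uniformly to the inclusion.
\end{lemma}

\begin{proof}
We may assume that $H-\de>1$, and we are free to pass to subsequences. Since $|1-\bar\theta^{\,2}|^2\le8(1-|\Re\theta|)$, we have
\[
|q_k-1|\le|\rho_k^2-1|+2\rho_k|\rho_k-1|+\big(8\rho_k\big)^{1/2}\big(\rho_k\langle1-|\Re\theta|\rangle\big)^{1/2}.
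\]
Thus $q_k\to1$ in $L^1(Z)$. The $q_k$ are holomorphic, so the convergence is locally uniform. Hence $\rho_k\ge1-o(1)$ at every point of $Z[\de/8,H-\de/8]$.

By Fubini's theorem, we can choose $a\in(\de/8,\de/4)$ and $b\in(H-\de/4,H-\de/8)$ so that, along a subsequence, $\rho_k\to1$ in $L^1$ on the circles $y=a$ and $y=b$. Put $U=Z(\de/2,H-\de/2)$.

We claim that for large $k$, every noncontractible loop $\ga$ of length $1$ that meets $U$ lies in $Z(a,b)$. Otherwise $\ga$ has a subarc $\alpha$ in $Z[a,b]$ that meets $U$ and has its endpoints on the two circles. If the endpoints are on different circles, then
\[
\ell_{\rho_k}(\alpha)\ge(1-o(1))(b-a)>1,
\]
which is impossible. So they are on the same circle. Let $s$ be the horizontal displacement of $\alpha$. Its vertical variation is at least $\de/2$, and therefore
\[
1\ge\ell_{\rho_k}(\alpha)\ge(1-o(1))\sqrt{s^2+\de^2/4}.
\]
In particular $|s|\le2$. The horizontal arc homotopic to $\alpha$ has length at most $|s|+o(1)$. For large $k$, replacing $\alpha$ by this arc shortens $\ga$, which contradicts admissibility. This proves the claim.

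Lemma \ref{lem:calibration} now gives $\rho_k=|w_k'|$ on $U$, with $w_k$ holomorphic and $\int_0^1w_k'\,dx=1$. Since $\rho_k\to1$ in $L^2$, every subsequential limit of $w_k'$ is a constant of modulus one. Its mean is $1$, so $w_k'\to1$ locally uniformly. After adding constants, $w_k$ converges to the identity locally uniformly on $U$. The inverse maps are the required flat cylinders.
\end{proof}

\begin{prop}\label{prop:long}
Let $(\rho,\mu)$ be an extremal pair on $X$.
\begin{itemize}
\item[{\rm (a)}] If $T\ge2$ and $Z[-1,T+1]$ is conformally and essentially embedded in $X$, then
\[
\cD(Z(0,T))\le10 .
\]
\item[{\rm (b)}] There is an absolute constant $T_0$ such that every essential annulus conformally equivalent to a cylinder of height at least $T_0$ contains a long flat cylinder.
\end{itemize}
\end{prop}

\begin{proof}
Write $Z=Z(0,T)$. Let $\rho'$ equal $1$ on $Z$, equal $\max(\rho,1)$ on the two collars $Z[-1,0]$ and $Z[T,T+1]$, and equal $\rho$ elsewhere. This metric is admissible. Indeed, a noncontractible loop that meets $Z$ either crosses a collar or winds around inside $Z[-1,T+1]$, and on all other loops $\rho'\ge\rho$. Lemma \ref{lem:beurling} gives $\int_Z\rho^2\le T+2$. Every horizontal circle has length at least $1$, so $\int_Z\rho\ge T$. It follows that
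\begin{equation}\label{eq:L2}
\int_Z(\rho-1)^2\le2\qquad\text{and}\qquad\int_Z\rho\le T+1 .
\end{equation}

Each loop has $\rho$-length $1$. So by (\ref{eq:pair}), the loops that meet $Z(1,T-1)$ have mass at least $\int_{Z(1,T-1)}\rho^2\ge T-2$. Those among them that leave $Z$ spend Euclidean length at least $1$ in $Z(0,1)\cup Z(T-1,T)$. Their mass is at most the integral of $\rho$ over this set, which is less than $5$ by (\ref{eq:L2}). Hence the loops contained in $Z$ have mass at least $T-7$. Each of them has horizontal variation at least $1$, so
\[
\int_Z\rho\,\langle|\Re\theta|\rangle\ge T-7 .
\]
Together with (\ref{eq:L2}), this proves (a).

If (b) failed, there would be counterexamples with heights tending to infinity. By (a), they would contain subcylinders of height $3$ with defects tending to zero. Lemma \ref{lem:closing} with $\de=1/2$ would then give flat cylinders of height $2$, a contradiction.
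\end{proof}

\subsection{Limits of extremal pairs}

We write $X_k\to X$ if there are $T_k\to\infty$ and smooth $\pi_1$-injective embeddings $X_{T_k}\to X_k$, such that suitable conformal background metrics of the $X_k$ pull back to metrics converging smoothly, on compact sets, to that of $X$. We identify $X_{T_k}$ with its image. On a relatively compact disk or annulus in $X$, holomorphic coordinates for $X_k$ can be chosen to converge smoothly to a given one for $X$. Convergence in Teichm\"uller space is an instance of this notion.

\begin{prop}\label{prop:compact}
Let $X_k\to X$, and let $(\rho_k,\mu_k)$ be extremal pairs on $X_k$. Along a subsequence, $\rho_k\to\rho$ in $L^2_\loc$, where $(\rho,\mu)$ is an extremal pair on $X$. Moreover,
\[
\liminf_k\mu_k(O)\ge\mu(O)
\]
for every open set $O$ of loops contained in a fixed compact subset of $X$.
\end{prop}

\begin{proof}
Fix $T$. There is $\Lambda$ such that, for large $k$, every noncontractible loop in $X_k$ that meets $X_T$ has background length at least $1/\Lambda$ in $X_{T+1}$. Replace $\rho_k$ by $\Lambda$ on $X_T$ and by $\max(\rho_k,\Lambda)$ on $X_{T+1}\setminus X_T$. The new metric is admissible, so Lemma \ref{lem:beurling} bounds $\int_{X_T}\rho_k^2$ independently of $k$. By Theorem \ref{thm:reg}(i) and Rellich's theorem, a subsequence of $\rho_k$ converges in $L^2_\loc$ to some $\rho\in W^{1,2}_\loc$. Its precise representative is admissible by Lemma \ref{lem:precise}(b).

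The loops that meet $X_T$ have $\mu_k$-mass at most $\Lambda\int_{X_{T+1}}\rho_k$, which is bounded. For large $k$, each component of $X_{T+2T_0}\setminus X_T$ contains a long flat cylinder, by Proposition \ref{prop:long}(b). By Lemma \ref{lem:circles}, almost every loop that meets $X_T$ therefore stays in $X_{T+2T_0}$.

Let $m(\ga)$ be the least $T\ge0$ such that $\ga$ meets $X_T$. This is a continuous function of $\ga$. Choose continuous functions $0\le\chi_j\le1$ that equal $1$ on $[0,j]$ and vanish on $[j+1,\infty)$. Let $\mu_k^j=\chi_j(m)\mu_k$, with barycenter $\beta_k^j\le\rho_k$. By Lemma \ref{lem:tight} and a diagonal argument, we may assume that, for each $j$,
\[
\beta_k^j\to b^j\text{ weakly in }L^2,\qquad \mu_k^j\to\mu^j,
\]
where $\mu^j$ has a barycenter $\beta^j\le b^j\le\rho$. Writing $|\cdot|$ for total mass, we have
\[
|\mu^j|\le\int\ell_\rho\,d\mu^j=\int\rho\beta^j\le\int\rho\, b^j=\lim_k\int\rho_k\beta_k^j=\lim_k|\mu_k^j|=|\mu^j| .
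\]
Hence $\ell_\rho=1$ $\mu^j$-almost everywhere, and $\beta^j=b^j$. On $X_j$ we have $\beta_k^j=\rho_k$, so $\beta^j=\rho$ there. Since $\mu^j=\chi_j(m)\mu^{j+1}$, the measures $\mu^j$ increase to a measure $\mu$, and $(\rho,\mu)$ is an extremal pair. The last statement follows from the weak convergence of $\mu_k^j$ for a large fixed $j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:minarea}}

\begin{proof}[Proof of Theorem \ref{thm:minarea}]
If $n=0$, this is Theorem \ref{thm:reg}. Suppose that $n\ge1$. The double of $X_k$ across its boundary circles, with truncation height $T=k$, is a closed Riemann surface, so it has an extremal pair by Theorem \ref{thm:reg}. The double retracts onto the truncated surface, so these doubles converge to $X$ in the sense above. Proposition \ref{prop:compact} gives an extremal pair on $X$. In the rest of the proof, $(\rho,\mu)$ is {\it any} extremal pair on $X$.

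We first prove (ii). By Proposition \ref{prop:long}(b), each end contains a long flat cylinder $F$. Let $U$ be the punctured disk bounded by a horizontal circle of $F$. By Lemma \ref{lem:circles}, almost every loop that meets $U$ lies in $U\cup F$. Lemma \ref{lem:calibration} gives $\rho=|dw|$ on $U$, and we choose the sign of $w$ so that $dw/d\zeta$ has mean $1$ on circles.

By (\ref{eq:L2}), the function $|dw/d\zeta|-1$ is square integrable near the puncture. So the periodic holomorphic function $dw/d\zeta$ is bounded there, and
\begin{equation}\label{eq:asymp}
w=\zeta+c+O(e^{-2\pi\Im\zeta})
\end{equation}
for some constant $c$. On $U\cap F$, the map $w$ agrees with the flat coordinate of $F$ up to sign and translation. Thus $e^{2\pi iw}$ has a simple zero at the puncture, has no other zeros, and maps $\partial U$ onto a circle centered at $0$. By the argument principle it is conformal. This proves (ii).

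To prove (i), note that $\mathcal A(\rho)<\infty$ by (\ref{eq:asymp}). Let $\rho'$ be admissible, with $\mathcal A(\rho')<\infty$. Let $X_T'$ be obtained by cutting each end along the circle $\Im w=T+\Im c$. By Lemma \ref{lem:circles}, almost every loop that meets $X_T'$ is contained in it. Integrating $\ell_{\rho'}\ge\ell_\rho$ over these loops gives
\[
\int_{X_T'}(\rho')^2\,dA-\int_{X_T'}\rho^2\,dA\ge\int_{X_T'}(\rho'-\rho)^2\,dA .
\]
By (\ref{eq:asymp}), the symmetric difference of $X_T$ and $X_T'$ has background area tending to zero. Both $\rho-1$ and $\rho'-1$ are square integrable on the ends, so the integrals of $\rho^2$ and $(\rho')^2$ over this symmetric difference tend to zero. We conclude that
\[
\mathcal A(\rho')\ge\mathcal A(\rho)+\int_X(\rho'-\rho)^2\,dA,
\]
which proves (i).

Finally, $q=dw^2$ near each puncture, so $q$ is not identically zero and has finitely many zeros. Since $\rho^2\ge|q|$, the $\rho$-distance between distinct points is positive. It is continuous by Lemma \ref{lem:precise}(a), and the ends have infinite length. This proves (iii).
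\end{proof}

The proof shows that the metric of every extremal pair is the minimal area metric. This is how we will recognize minimal area metrics in the next section.

\section{String vertices}\label{sec:vertices}

\subsection{Maximal cylinders}

Let $f:Z(a,b)\to X$ be a flat cylinder. An {\it extension} of $f$ is a holomorphic continuation to a taller cylinder under which $\rho$ still pulls back to $|dw|$. Injectivity is not required. A {\it maximal cylinder} is a long flat cylinder with no extension.

\begin{lemma}\label{lem:maximal}
Every long flat cylinder lies in a unique maximal cylinder. Distinct maximal cylinders are disjoint and are not homotopic. There is exactly one maximal cylinder around each puncture. It is semi-infinite, and all the other maximal cylinders have finite height.
\end{lemma}

\begin{proof}
Let $f$ be the largest extension of a long flat cylinder. By Lemma \ref{lem:circles} and analytic continuation, $f^*q=dw^2$ throughout. We check that $f$ is injective.

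If $f(w_1)=f(w_2)$ with $w_1\ne w_2$, then the transition map from $w_1$ to $w_2$ preserves $dw^2$. So $f(w)=f(\pm w+c)$ wherever both sides are defined. With the minus sign, the map $w\mapsto c-w$ has a fixed point in the cylinder, and $f'$ vanishes there. This is impossible. With the plus sign and $c$ real, $f$ would not be injective on the original cylinder. With the plus sign and $c$ not real, $f$ would extend to a nonconstant holomorphic map from a torus into the hyperbolic surface $X$. Hence $f$ is an embedding.

If two maximal cylinders meet, their coordinates differ by $w\mapsto\pm w+c$, because $q=dw^2$ in both. By maximality they coincide.

Suppose that two disjoint maximal cylinders $F_1,F_2$ are homotopic. Let $U$ be the annulus between a horizontal circle of $F_1$ and one of $F_2$. Almost every loop that meets $U$ lies in the annulus $F_1\cup U\cup F_2$, so Lemma \ref{lem:calibration} gives $\rho=|dw|$ on $U$. Near each boundary circle of $U$, the map $w$ is a flat coordinate of $F_1$ or $F_2$. By the argument principle, $w$ maps $U$ conformally onto a straight cylinder. Thus $F_1$ extends across $U$, which is a contradiction.

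The last statements now follow from Theorem \ref{thm:minarea}(ii), because an annulus of infinite height in a surface of finite type must surround a puncture.
\end{proof}

We normalize the maximal cylinder at each puncture to have coordinate $w\in Z(0,\infty)$. It is unique up to a real translation, and $e^{2\pi iw}$ is the {\it canonical local coordinate}. By Lemma \ref{lem:maximal}, a surface is a vertex if and only if it has no maximal cylinder of finite height.

\subsection{Sewing and cutting}\label{sec:sewing}

Take finitely many surfaces $Y_v$ with their minimal area metrics, and a set of disjoint pairs of their punctures. For each pair, with coordinates $w$ and $w'$, choose $t\ge0$ and a twist $s\in\R/\Z$. Remove $\{\Im w\ge1+t\}$ and $\{\Im w'\ge1+t\}$, and identify what remains of the two cylinders by
\[
w+w'=s+i(1+t).
\]
This produces a flat {\it neck} of height $1+t$. We assume that the resulting surface $X$ is connected. The metrics of the pieces fit together to a metric $\rho$ on $X$. In the terminology of \cite{Z93}, a neck consists of two stubs of length $1/2$ and a propagator of length $t$.

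\begin{prop}\label{prop:sew}
The sewn metric is the minimal area metric of $X$. The cylinders at the unsewn punctures remain maximal. If every $Y_v$ is a vertex, then the maximal cylinders of finite height in $X$ are exactly the necks with $t>0$.
\end{prop}

\begin{proof}
A loop that crosses a neck from end to end has length at least $1$. Any other noncontractible loop lifts to a loop of the same length in some $Y_v$, and the lift is noncontractible. So $\rho$ is admissible. Take an extremal pair on each $Y_v$, and keep the loops that miss the cylinders at the sewn punctures. Add Lebesgue measure on the horizontal circles of each neck. By Lemma \ref{lem:circles}, the resulting measure satisfies (\ref{eq:pair}). Hence $\rho$ is the minimal area metric.

Call $Y_v$ minus its cylinders at the sewn punctures the {\it core} of $Y_v$. The core has conformally isometric neighborhoods in $Y_v$ and in $X$. So an extension of a neck, or of the cylinder at an unsewn puncture, would give an extension of a maximal cylinder of some $Y_v$. Thus none of them has an extension.

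Now let every $Y_v$ be a vertex, and let $F$ be a maximal cylinder of $X$. If $F$ meets a neck, then by Lemma \ref{lem:circles} they share horizontal circles. Neither has an extension, so $F$ is that neck, and $t>0$ because $F$ is long. Otherwise $F$ lies in the core of some $Y_v$ and is a long flat cylinder of $Y_v$. It then surrounds an unsewn puncture.
\end{proof}

\begin{prop}\label{prop:cut}
Every surface $X$ is obtained by sewing vertices with all parameters $t$ positive.
\end{prop}

\begin{proof}
By Lemma \ref{lem:maximal}, the middle circles of the maximal cylinders of finite height are disjoint and pairwise nonhomotopic, and none surrounds a puncture. Cut along them, and prolong each half cylinder to a semi-infinite flat cylinder. The resulting surfaces $Y_v$ have negative Euler characteristic.

Collapsing each added part onto its boundary circle defines a map $Y_v\to X$ that is $\pi_1$-injective and does not increase lengths. So the metric on $Y_v$ is admissible. By Lemma \ref{lem:circles}, almost no loop of an extremal pair on $X$ meets a cut circle. Restricting the measure to each piece and adding the new horizontal circles therefore gives an extremal pair on $Y_v$.

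As in the proof of Proposition \ref{prop:sew}, the new semi-infinite cylinders have no extensions, so they are maximal. A maximal cylinder of finite height in $Y_v$ would be disjoint from all the semi-infinite ones. It would then be a long flat cylinder in $X$ that is disjoint from every maximal cylinder of $X$, which is impossible. Hence each $Y_v$ is a vertex. A maximal cylinder of height $H$ in $X$ is recovered by sewing with $t=H-1>0$.
\end{proof}

\subsection{Continuity in moduli}

\begin{prop}\label{prop:cont}
Let $X_k\to X$ in Teichm\"uller space.
\begin{itemize}
\item[{\rm (a)}] If $X$ is not a vertex, then $X_k$ is not a vertex for large $k$.
\item[{\rm (b)}] Let $f_k$ and $f$, defined on $Z(0,\infty)$, be the maximal cylinders at corresponding punctures. After real translations of the domain, $f_k\to f$ locally uniformly.
\end{itemize}
\end{prop}

\begin{proof}
We identify compact parts of the surfaces so that their hyperbolic metrics converge smoothly. It suffices to argue along subsequences. By Proposition \ref{prop:compact} and uniqueness, $\rho_k$ converges in $L^2_\loc$ to the minimal area metric $\rho$ of $X$.

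Let $Z=Z(0,H)$ be a long flat cylinder of $X$ that is relatively compact in a larger flat cylinder. There are conformal embeddings of $Z$ in $X_k$ that converge smoothly to the given one. In these coordinates $\rho_k\to1$ in $L^2(Z)$. By Lemma \ref{lem:circles} and the last statement of Proposition \ref{prop:compact}, the loops contained in $Z$ have $\mu_k$-mass at least $H-o(1)$. Each of them has horizontal variation at least $1$. So
\[
\int_Z\rho_k\langle|\Re\theta|\rangle\ge H-o(1),\qquad \int_Z\rho_k\to H,
\]
and the defect of $Z$ in $X_k$ tends to zero. By Lemma \ref{lem:closing}, every slightly smaller cylinder is a limit of flat cylinders of $X_k$. This proves (a).

For (b), apply the same argument to long subcylinders of $f$. The approximating cylinders surround the puncture, so they lie in $f_k$ by Lemma \ref{lem:maximal}. Thus there are constants $c_k$ such that $f_k(\cdot+c_k)$ is defined on any given compact subset of $Z(0,\infty)$ for large $k$, and converges there to $f$. In particular, $\liminf\Im c_k\ge0$.

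Suppose that $\Im c_k\ge\eta>0$ along a subsequence. The maps $f_k(\cdot+c_k)$ are then defined on $Z(-\eta,\infty)$, and they do not increase hyperbolic distances. A further subsequence converges locally uniformly to a holomorphic continuation of $f$, which is injective by Hurwitz's theorem. Since $\rho_k\to\rho$ in $L^2_\loc$, this continuation pulls $\rho$ back to $|dw|$. This contradicts the maximality of $f$. Therefore $\Im c_k\to0$, which proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:vertices}}

\begin{proof}[Proof of Theorem \ref{thm:vertices}]
By Proposition \ref{prop:long}(b), a vertex contains no essential annulus of height at least $T_0$ other than those around punctures. By the collar lemma, the lengths of its closed hyperbolic geodesics are bounded below by an absolute constant. Mumford's compactness theorem \cite{hubbard} then shows that $\cV_{g,n}$ is relatively compact. It is closed by Proposition \ref{prop:cont}(a), and the continuity of the coordinates is Proposition \ref{prop:cont}(b). This proves (i).

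In (ii), existence is Proposition \ref{prop:cut}. For any decomposition as in (ii), Proposition \ref{prop:sew} shows that the sewn metric is the minimal area metric and that the necks are its maximal cylinders of finite height. So the necks are determined by $X$, and they determine the pieces, the parameters and the twists.

For (iii), note that the sewn surface depends continuously on the pieces, their local coordinates, and the parameters $t\ge0$ and $s$. By Proposition \ref{prop:sew}, a single sewing of vertices gives a vertex when $t=0$ and does not give one when $t>0$. So the surfaces with $t=0$ lie in $\partial\cV_{g,n}$.

Conversely, let $X\in\partial\cV_{g,n}$, and choose $X_k\to X$ with $X_k\notin\cV_{g,n}$. Decompose each $X_k$ as in (ii). After passing to a subsequence, the combinatorial type is fixed, and it has at least one neck. The heights of the necks are bounded because $X_k$ converges in $\cM_{g,n}$. By (i), we may therefore assume that the pieces, their coordinates, the parameters and the twists all converge. Hence $X$ is sewn from vertices with parameters $t\ge0$.

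Since $X$ is a vertex, Proposition \ref{prop:sew} shows that all these parameters are zero. Carry out all the sewings but one. By Proposition \ref{prop:sew} again, this gives one or two vertices, and it does not change the maximal cylinders at the two remaining punctures. The last sewing, with $t=0$, produces $X$.
\end{proof}

\end{document}
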